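# The topology of the CLE backbone: beads, rigidity, and recovering κ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Remove from the closed unit disk the region inside the outer boundary of each loop of a $\mathrm{CLE}_\kappa$. For $\kappa\in(8/3,4]$, what remains is almost surely homeomorphic to the Sierpiński carpet. We show that for $\kappa\in(4,8)$, where this set is called the backbone, its topology is random. Two independent backbones almost surely have no homeomorphic non-empty open subsets, and a single backbone has no local symmetries. Moreover, the homeomorphism type of any non-empty open subset determines $\kappa$. The homeomorphisms are not assumed to extend to the plane.

The parameter is recovered from an exact formula for the probability that some loop touches all three sides of a conformal triangle. As a further application, we show that the topology of a chordal $\mathrm{SLE}_\kappa$ curve with $\kappa\in(4,8)$ determines $\kappa$.

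## 1 Introduction

### 1.1 Overview

Let $\Gamma$ be a $\mathrm{CLE}_\kappa$ in the unit disk $\mathbf D$ [She09, SW12]. The **filling** $L^\bullet$ of a loop $L$ is the complement of the unbounded component of $\mathbf C\setminus L$. We study the compact set
$$K=\overline{\mathbf D}\setminus\bigcup_{L\in\Gamma}\operatorname{int}(L^\bullet).$$
When $\kappa\le4$ the loops are simple, disjoint, and do not meet $\partial\mathbf D$. Whyburn's theorem [Why58] then makes $K$ a Sierpiński carpet, so its topology remembers neither the sample nor $\kappa$.

When $\kappa\in(4,8)$ the loops touch one another and Whyburn's theorem does not apply. We then call $K$ the **backbone**. For $\kappa=6$ it is the continuum version of the set of sites of critical percolation which have two disjoint open paths to the boundary; see [NQSZ23]. We ask whether the homeomorphism type of the backbone is deterministic, and whether it depends on $\kappa$.

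Curien, Miermont and Riera [CMR25] raise the first question for the scaling limits of planar maps with large faces, which are expected to be described by CLE. They prove that these limits are carpets in the dilute phase. The dense phase, which corresponds to $\kappa\in(4,8)$, is left open there.

The closest earlier result is due to Yearwood [Yea22]. He shows that for $\kappa\in(4,8)$, almost surely no homeomorphism of the closed half-plane takes the range of an $\mathrm{SLE}_\kappa$ to the range of an independent copy. We borrow his idea of reading a random sequence from successive left-right crossings. His theorem concerns ambient homeomorphisms, which preserve the boundary, the marked points and the complementary components. It does not separate different values of $\kappa$ under a general coupling. For a rigidity theorem about the Brownian sphere in the quasisymmetric category, see [MT26].

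Our decomposition of the backbone resembles the pocket decomposition of Miller and Sheffield [MS17]. They realize the outer boundary of a non-simple SLE as a pair of Gaussian free field flow lines started at an interior point. Below a critical angle gap, two flow lines bounce off each other. The pockets between them then contain conditionally independent copies of one conformally invariant object, so that questions about the whole configuration can be answered one pocket at a time [MS17, Theorems 1.7, 1.11, 1.13–1.15].

We consider the outer boundaries of two touching CLE loops, and call the pockets between them *beads*. There are three steps.

1. Beads can be recognized in the abstract topological space $K$. So can the ordered sequence of loops which cross a bead, and whether consecutive ones touch (Section 3).
2. In every bead, the touching events form a sequence of independent coin tosses (Section 4).
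3. The bias of the coin is an explicit, strictly increasing function of $\kappa$ (Section 5).

The third step uses the boundary length processes of [DMS21]. Gwynne and Pfeffer [GP20] used the fluctuation theory of these processes earlier, for a different topological question about SLE.

### 1.2 Statements of main results

#### 1.2.1 Homeomorphisms of backbones

An open subset of a backbone always means a non-empty relatively open subset.

**Theorem 1.1.** *Let $K_1,K_2$ be backbones with parameters $\kappa_1,\kappa_2\in(4,8)$.*

*(i) If $\kappa_1\ne\kappa_2$, then under any coupling, almost surely no open subset of $K_1$ is homeomorphic to an open subset of $K_2$.*

*(ii) The same conclusion holds if $\kappa_1=\kappa_2$ and $K_1,K_2$ are independent.*

*(iii) Almost surely, every homeomorphism between two open subsets of $K_1$ is the identity.*

By (ii), every homeomorphism type has probability zero. A homeomorphism of $\overline{\mathbf D}$ which takes loops to loops also takes fillings to fillings, so we obtain the following.

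**Corollary 1.2.** *In the setting of (i) or (ii), almost surely no homeomorphism of $\overline{\mathbf D}$ takes the outermost loops of the first ensemble onto those of the second.*

*Remark 1.3.* One expects backbones to be the maximal pieces without cut points both of the CLE gasket with its chemical metric and of the dense-phase spaces of [CMR25]. We do not prove either identification, and we make no claim about those spaces.

#### 1.2.2 Loops touching three sides

A **conformal triangle** is a Jordan domain with three marked boundary points. Any two conformal triangles are conformally equivalent.

**Theorem 1.4.** *For $\kappa\in(4,8)$, the probability that some loop of a $\mathrm{CLE}_\kappa$ in a conformal triangle touches all three sides is*
$$p(\kappa)=\sin\Big(\frac{8\pi}{\kappa}\Big)\left(\frac\kappa4\cot\Big(\frac{\pi\kappa}4\Big)+\cot\Big(\frac{4\pi}\kappa\Big)\right).\tag{1.1}$$
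*The function $p$ takes values in $(0,1)$ and is strictly increasing.*

We have $p(6)=1/2$, in agreement with the self-duality of percolation. At the FK-Ising value, $p(16/3)=1-4/(3\sqrt3)$. A different touching probability, that the loop around a given interior point meets the boundary, is computed in [ASYZ24].

#### 1.2.3 Chordal SLE

**Theorem 1.5.** *Let $\kappa_1\in(4,8)$ and $\kappa_2\in(0,\infty)\setminus\{\kappa_1\}$. Let $\eta_i$ be a chordal $\mathrm{SLE}_{\kappa_i}$ in $\mathbf H$ from $0$ to $\infty$. Under any coupling, almost surely no homeomorphism of $\overline{\mathbf H}$ takes $\eta_1$ to $\eta_2$, viewed as curves modulo parameterization.*

## 2 Preliminaries

We collect here the known results that we use. From now on,
$$\kappa\in(4,8),\qquad \alpha=\kappa/4\in(1,2),\qquad \beta=4/\kappa\in(1/2,1),\qquad\gamma=4/\sqrt\kappa .$$

### 2.1 Conformal loop ensembles

We work with non-nested CLE. The results of [She09] assumed the continuity and reversibility of certain SLE processes, and these were proved in [MS16a, MS16b]. Let $\Gamma$ be a $\mathrm{CLE}_\kappa$ in a Jordan domain $D$.

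**(C1)** The law of $\Gamma$ is conformally invariant. Almost surely, for each $\epsilon>0$ only finitely many loops have spherical diameter larger than $\epsilon$ [MS17, Theorem 1.17].

**(C2)** Almost surely, each filling is the closure of a Jordan domain, and any two fillings are nested or have disjoint interiors. Each fixed point of $D$ is almost surely in the interior of a filling. The first assertion is a form of SLE duality; see [MS17, Section 4], [NQSZ23] and [ACSW24].

**(C3)** Almost surely, every arc of $\partial D$ meets a loop, and each loop meets $\partial D$ either nowhere or in a Cantor set of zero harmonic measure. These are standard properties of the boundary intersections of the curves in (C5).

**(C4)** Let $X\subseteq\overline D$ be a deterministic compact set with $X\cup\partial D$ connected. Condition on the loops which meet $X$, and remove $X$ and the fillings of these loops from $D$. The loops in the remaining components are independent $\mathrm{CLE}_\kappa$'s. See [She09, Theorem 5.4] and [GMQ21, Section 3]. We only need this for boundary arcs and for the part in $\overline D$ of a polygonal path.

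**(C5)** Let $D=\mathbf H$. For a loop $L$ meeting $\mathbf R_+$, let $I_L$ be the convex hull of $L\cap\mathbf R_+$. For each $L$ with $I_L$ maximal, take the arc of $L$ which joins the endpoints of $I_L$ and otherwise avoids $\mathbf R_+$. This arc contains $L\cap\mathbf R_-$. These arcs, in order, are the excursions away from $\mathbf R_+$ of an $\mathrm{SLE}_\kappa(\kappa-6)$ from $0$ to $\infty$ with force point at $0^+$ [She09, Theorem 5.4]. This curve hits both half-lines arbitrarily close to $0$ and to $\infty$.

By (C3), Fubini's theorem and conformal invariance, a fixed boundary point almost surely lies on no loop.

### 2.2 Boundary visits in quantum time

Fix $\rho\in\{0,\kappa-6\}$. Let $\eta$ be an $\mathrm{SLE}_\kappa(\rho)$ in $\mathbf H$ from $0$ to $\infty$ with force point at $0^+$. Take an independent $\gamma$-quantum wedge of weight $3\gamma^2/2-2+\gamma^2\rho/4$, embedded in $(\mathbf H,0,\infty)$. Write $\nu$ for its boundary length measure, and parameterize $\eta$ by quantum natural time.

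**Proposition 2.1** ([DMS21]). *The sets*
$$\mathcal L=\{(t,\nu([\eta(t),0])):\eta(t)\in(-\infty,0]\}\quad\text{and}\quad\mathcal R=\{t:\eta(t)\in[0,\infty)\}$$
*are independent. For a suitable unit of time, $\mathcal L$ is the closed range of a bivariate subordinator $(\tau,H)$ with*
$$\mathbf E\,e^{-a\tau_u-\lambda H_u}=e^{-u\Psi(a,\lambda)},\qquad\Psi(a,\lambda)=\frac{a-\lambda^\alpha}{a^\beta-\lambda}.\tag{2.1}$$
*The set $\mathcal R$ is the closed range of a stable subordinator of index*
$$r=1-\frac{2(\rho+2)}\kappa.\tag{2.2}$$

We explain how to read this from the literature. By [DMS21, Theorem 1.15], $\eta$ cuts the wedge into two independent forested wedges. Their weights are $\gamma^2-2$ on the left and $w=\gamma^2-2+\gamma^2\rho/4$ on the right. Time along $\eta$ is the generalized length of either forested boundary. Thus $\mathcal L$ is a function of the left surface and $\mathcal R$ is a function of the right one.

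In particular the law of $\mathcal L$ does not depend on $\rho$. When $\rho=0$, the left boundary length process is $\alpha$-stable with only negative jumps [DMS21, Theorem 1.18], and $\mathcal L$ is the closed range of its descending ladder process. The exponent (2.1) is then given by [Ber96, Theorem VII.4].

On the right, $\eta$ meets $\mathbf R_+$ at the pinch points of a wedge of weight $w$. In boundary length, these form the range of a stable subordinator of index $1-2w/\gamma^2$. Generalized length is obtained from boundary length by applying an independent $\beta$-stable subordinator; see [AHSY23] for these two facts. The composition has index $\beta(1-2w/\gamma^2)=r$.

## 3 Beads are determined by the topology

This section is deterministic. We first describe how a finite set disconnects the complement of a family of Jordan domains. We then use this description to recognize beads and the faces which cross them.

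### 3.1 Finite cut sets

A **packing** is a family of disjoint Jordan domains in the sphere $\widehat{\mathbf C}$, only finitely many of which have diameter above any given positive number. These domains are its **faces**, and the complement $K$ of their union is its **residual set**. Two faces **touch** if their closures meet.

By (C1) and (C2), a backbone is a residual set. Its faces are the interiors of the maximal fillings, together with the **exterior face** $\widehat{\mathbf C}\setminus\overline{\mathbf D}$.

Let $S\subset K$ be finite. Only finitely many faces $F$ have two or more points of $S$ on their boundary. In each of them, join a point $o_F\in F$ to the points of $S\cap\partial F$ by arcs in $F$ which meet only at $o_F$. Let $T(S)$ be the finite plane graph formed by $S$ and these arcs.

**Lemma 3.1.** *The map $V\mapsto K\cap V$ is a bijection from the components of $\widehat{\mathbf C}\setminus T(S)$ to those of $K\setminus S$. In particular, $S$ disconnects $K$ if and only if $T(S)$ contains a cycle.*

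*Proof.* Call a component of $F\setminus T(S)$, for a face $F$, a *sector*. Each sector is adjacent to exactly one component of $\partial F\setminus S$, which we call its *rim*. A sector and its rim lie in the same $V$, so $K\cap V\neq\emptyset$ for every $V$. The sets $K\cap V$ are relatively open and partition $K\setminus S$. It remains to show that they are connected.

Suppose that $K\cap V$ is the disjoint union of relatively open sets $A_1,A_2$. Each rim in $V$ lies in one of them. Let $V_i$ be the union of $A_i$ with the sectors whose rims lie in $A_i$. Then $V_1,V_2$ partition $V$.

We claim that $V_i$ is open. Sectors are open, so consider $z\in A_i$. Choose a round disk $N\subseteq V$ containing $z$ with $N\cap K\subseteq A_i$. If $w\in N$ lies in a face $F$, then a path in $N$ from $w$ to $z$ first meets $\partial F$ on the rim of the sector containing $w$. This point is in $A_i$, so $w\in V_i$. Thus $N\subseteq V_i$, which proves the claim. Since $V$ is connected, one of the $A_i$ is empty. ∎

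Taking $S$ to be a single point shows that a residual set has no cut points.

### 3.2 Beads and their signatures

A **bead** between distinct faces $F,F'$ is a Jordan domain $W$, disjoint from $F\cup F'$, whose boundary is the union of an arc of $\partial F$ and an arc of $\partial F'$ with the same endpoints $x,y$. We call the two open arcs its **sides** and $x,y$ its **terminals**. We will use two elementary facts of plane topology.

- If two disjoint Jordan domains share an open boundary arc, then their union with that arc is open.
- If $\overline F\cap\overline{F'}$ contains at least two points, then the components of $\widehat{\mathbf C}\setminus(\overline F\cup\overline{F'})$ are beads. Each component of $\partial F\setminus\overline{F'}$ is a side of exactly one of them.

Put $K_W=K\cap\overline W$. Every face is contained in $W$ or disjoint from $\overline W$. Hence $K_W$ is the residual set of the packing formed by the faces in $W$ and $E=\widehat{\mathbf C}\setminus\overline W$. By the first fact, $K_W\setminus\{x,y\}$ is open in $K$.

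A face in $W$ is **crossing** if its closure meets both sides. Crossing faces are linearly ordered from $x$ to $y$. We call $(W,x,y)$ **regular** if:

- **(R1)** no face in $W$ has $x$ or $y$ on its boundary;
- **(R2)** no point of $\partial W$ is on the boundary of two faces in $W$;
- **(R3)** the crossing faces are ordered like $\mathbf Z$.

In this case, list the crossing faces in order as $(G_n)$ and set
$$\xi_n=\mathbf 1\{G_n\text{ touches }G_{n+1}\}.$$
Call two one-sided sequences *equivalent* if they agree after a finite initial segment is deleted from each. The **signature** of $(W,x,y)$ is the equivalence class of $(\xi_n)_{n\ge0}$. It does not depend on the choice of $G_0$. These definitions make sense for any Jordan domain with two marked boundary points and a packing inside it.

**Lemma 3.2.** *Let $K,K'$ be residual sets and let $\Phi\colon U\to U'$ be a homeomorphism between open subsets of $K$ and $K'$. Suppose that $(W,x,y)$ is a regular bead with $K_W\subsetneq U$. Then $\Phi(K_W)=K'_{W'}$ for a bead $W'$ with terminals $x'=\Phi(x)$ and $y'=\Phi(y)$.*

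*Proof.* By Lemma 3.1 and (R1), $K_W\setminus\{x,y\}$ is connected. Its image is therefore connected. The image is open in $K'$, and it is closed in $K'\setminus\{x',y'\}$ because $\Phi(K_W)$ is compact. It is thus a component of $K'\setminus\{x',y'\}$. It is not the only component, since $U\neq K_W$.

By Lemma 3.1, the graph $T(\{x',y'\})$ consists of at least two arcs from $x'$ to $y'$, and $\Phi(K_W)=K'\cap\overline V$ for a Jordan domain $V$ bounded by two of them. Let $F,F'$ be the faces containing these two arcs. Let $J\subset\partial F$ and $J'\subset\partial F'$ be the rims which lie in $V$.

Suppose that $z\in J\cap J'$. Then there is a crosscut of $V$ from $o_F$ through $z$ to $o_{F'}$ which meets $K'$ only at $z$. It separates $x'$ from $y'$ in $\overline V$, so $z$ is a cut point of $\Phi(K_W)$. This is impossible because $K_W$ is a residual set.

Hence $J,J'$ are disjoint crosscuts of $V$ from $x'$ to $y'$. The region $W'$ between them is the required bead. ∎

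**Lemma 3.3.** *Let $(W,x,y)$ and $(W',x',y')$ be regular beads. If some homeomorphism $K_W\to K'_{W'}$ takes $x$ to $x'$ and $y$ to $y'$, then their signatures are equal.*

*Proof.* We describe the signature using only the topological space $K_W$ and the points $x,y$. Throughout, Lemma 3.1 is applied to the packing with residual set $K_W$.

*Crossing faces.* Suppose that $\{a,b\}\subset K_W\setminus\{x,y\}$ separates $x$ from $y$. The graph $T(\{a,b\})$ consists of at least two arcs from $a$ to $b$. One of them passes through $E$, since otherwise $\overline E\setminus\{a,b\}$ would join $x$ to $y$ in the complement of the graph. So $a,b\in\partial W$.

By (R2) there is exactly one other arc, passing through a face $G\subset W$. The resulting Jordan curve separates $x$ from $y$ precisely when $a,b$ lie on opposite sides of $W$. Conversely, any two points of $\partial G$ on opposite sides form a separating pair.

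Consequently, the sets $C_G=\overline G\cap\partial W$, for $G$ crossing, are the connected components of the graph whose edges are the separating pairs. They are disjoint by (R2).

*Their order.* The face $G$ precedes another crossing face $G'$ if and only if a separating pair in $C_G$ separates $x$ from $C_{G'}$.

*Touching.* We claim that distinct crossing faces $G,G'$ touch if and only if there are $a\in C_G$, $b\in C_{G'}$ and $c\in K_W$ such that $\{a,b,c\}$ disconnects $K_W$ and no proper subset does. By (R2), the only faces with $a$ on their boundary are $E,G$, and the only ones with $b$ on their boundary are $E,G'$. In particular $\{a,b\}$ does not disconnect.

If $c\in\overline G\cap\overline{G'}$, then $c\notin\partial W$ by (R2). The graph $T(\{a,b,c\})$ has a cycle through $G,G',E$. No two of the three points share two faces, so no proper subset disconnects.

Conversely, if $\{a,b,c\}$ is a minimal disconnecting set, then $T(\{a,b,c\})$ has a cycle through all three points and three distinct faces. These faces must be $E,G,G'$, and so $c\in\overline G\cap\overline{G'}$. ∎

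## 4 The law of the signatures

Let $K$ be the backbone of a $\mathrm{CLE}_\kappa$ in $\mathbf D$. A bead is **inner** if it does not contain the exterior face, or equivalently if it lies in $\mathbf D$. We show that inner beads contain independent CLEs, identify the law of their signatures, and check that they occur in every open subset of $K$.

### 4.1 The conditional law inside a bead

An **access path** is a polygonal path $P$ with rational vertices which starts outside $\overline{\mathbf D}$. Let $\mathcal G_P$ be the $\sigma$-algebra generated by the loops which meet $P$. We say that $P$ **exposes** an inner bead $W$ between $F$ and $F'$ if it meets $F$ and $F'$ and avoids $\overline W$.

**Lemma 4.1.** *Every inner bead is exposed by some access path, and so is every pair of inner beads with disjoint closures. For fixed $P$, the exposed beads and their terminals are $\mathcal G_P$-measurable. Given $\mathcal G_P$, the loops in these beads are independent $\mathrm{CLE}_\kappa$'s.*

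*Proof.* The complement of one closed Jordan disk, or of two disjoint ones, is connected. In our situation it contains the exterior face and the faces bounding the beads. Indeed, a face bounding one bead cannot lie in the other bead, since the two closures would then meet. This gives the first assertion.

If $P$ meets a filling, then it meets the corresponding loop. Hence $\mathcal G_P$ determines the faces whose closures meet $P$, and therefore the exposed beads and their terminals.

Let $W$ be exposed. A filling which meets $W$ lies in $\overline W$, so it misses $P$. On the other hand, $\partial W$ is covered by $\partial\mathbf D$ and loops which meet $P$. Thus $W$ is one of the components in (C4) for $X=P\cap\overline{\mathbf D}$. ∎

There are countably many access paths, and an exposed bead is specified by a rational point in it. It follows that *an almost sure property of CLE in a Jordan domain with two marked boundary points holds almost surely in all inner beads at once.*

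### 4.2 Crossing faces

Write $p(\kappa)$ for the probability in Theorem 1.4. Its value will be found in Section 5.

**Proposition 4.2.** *For a $\mathrm{CLE}_\kappa$ in a Jordan domain with two marked boundary points, (R1)–(R3) hold almost surely. The signature is represented by an i.i.d. Bernoulli$(p(\kappa))$ sequence.*

*Proof.* We noted (R1) in Section 2.1.

For (R2), work in $\mathbf D$ and suppose that two faces $G,G'\subset\mathbf D$ share a point $a\in\partial\mathbf D$. By (C3), $\overline G\cap\partial\mathbf D$ is infinite, so $G'$ lies in an inner bead between $G$ and the exterior face. The point $a$ must be a terminal of this bead. By Lemma 4.1 and (R1), this almost surely does not happen.

Now work in $(\mathbf H,0,\infty)$. By (C5), crossing faces accumulate at both marked points. By (C1) they accumulate nowhere else, which gives (R3). Let $G_0$ be the first crossing face which touches $[1,\infty)$, and let $G_1,G_2,\dots$ be its successors. Let $V_n$ be the unbounded component of $\mathbf H\setminus\overline{G_n}$.

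We claim that given $G_0,\dots,G_n$, the loops in $V_n$ form a $\mathrm{CLE}_\kappa$. Let $u_n$ and $v_n$ be the smallest and largest points of $\overline{G_n}\cap\mathbf R_+$. By (C3), $u_n<v_n$. Fix a rational $t>0$ and reveal the loops which meet $[0,t]$. If a crossing face touches $[0,t]$, then so do all of its predecessors. The revealed loops therefore determine the event $\{u_n\le t<v_n\}$ and, on this event, the faces $G_0,\dots,G_n$.

On this event, $V_n$ is one of the components in (C4) for $X=[0,t]$. These events belong to $\sigma(G_0,\dots,G_n)$, and their union over $t$ has probability one. The claim follows.

The domain $V_n$ is a conformal triangle, with one side in each of $\mathbf R_-$, $\partial G_n$ and $\mathbf R_+$. If $G_{n+1}$ touches $G_n$, then it touches all three sides.

Conversely, suppose that a face $G\subset V_n$ touches all three sides. Then $G$ is crossing. Any crossing face between $G_n$ and $G$ would have the points of $\overline{G_n}\cap\overline G$ on its boundary, contrary to (R2) for the CLE in $V_n$. Hence $G=G_{n+1}$.

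Therefore $\mathbf P[\xi_n=1\mid G_0,\dots,G_n]=p(\kappa)$. Since $\xi_0,\dots,\xi_{n-1}$ are determined by $G_0,\dots,G_n$, the sequence is i.i.d. ∎

### 4.3 Beads are dense

**Lemma 4.3.** *Almost surely, every open subset of $K$ contains $K_W$ for infinitely many inner beads $W$ with disjoint closures.*

*Proof.* We first show that no two faces share a boundary arc. If one of them is the exterior face, this follows from (C3). Otherwise, suppose that $F,G$ share an open arc $J$. Choose an access path $P$ which meets $F$ and avoids $\overline G$. Then $G$ is a face of the CLE in a component $O$ as in (C4). Since $F\cup J\cup G$ is open, $J$ is a free boundary arc of $O$, and so it has positive harmonic measure. This contradicts (C3) in $O$.

Now let $N$ be an open disk which meets $K$. By (C2), $K$ has empty interior, so $N$ contains a closed arc $J_0$ of the boundary of some face $F$. Choose an access path $P$ which meets $F$ and avoids $J_0$.

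By (C1), only finitely many faces have a closure which meets $P$ and comes within $\operatorname{dist}(P,J_0)/2$ of $J_0$. Each of these, other than $F$, meets $J_0$ in a closed nowhere dense set. Some open subarc $J\subset J_0$ is therefore at positive distance from all of them except $F$. It is a free boundary arc of a component $O$ as in (C4).

By (C3) in $O$, some face $G\subset O$ touches $J$, in a nowhere dense set without isolated points. Hence infinitely many beads between $F$ and $G$ have a side in $J$, and they have disjoint closures. Their sides are disjoint arcs of the Jordan curves $\partial F$ and $\partial G$, so the diameters of their boundaries tend to zero. At most one of these beads contains the exterior face. Thus all but finitely many are inner and have closures in $N$. ∎

## 5 Touching probabilities

We reduce Theorem 1.4 to a question about the order in which an SLE visits the two half-lines, and answer it with Proposition 2.1. The same calculation gives the estimate needed for Theorem 1.5.

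### 5.1 The last visit to the boundary

Let $\eta$ be as in Section 2.2, and let $T$ be the first time it hits $(-\infty,-1]$. Let $\theta(\kappa,\rho)$ be the probability that the last visit of $\eta$ to $\mathbf R$ before $T$ is on $\mathbf R_-$.

For $u\in(0,1)$, let $A_u$ be the ratio of a Gamma$(1-u)$ variable to an independent Gamma$(u)$ variable. It has density $\frac{\sin\pi u}{\pi}\frac{x^{-u}}{1+x}$ on $(0,\infty)$, and
$$\mathbf E A_u^s=\frac{\sin\pi u}{\sin\pi(u-s)}\qquad\text{for }u-1<\operatorname{Re}s<u.\tag{5.1}$$

**Proposition 5.1.** *With $r$ as in (2.2), we have $\theta(\kappa,\rho)=\mathbf P[ZA_\beta A_r>1]$. Here the three factors are independent and*
$$\mathbf P[Z>v]=\frac{v^{1-\beta}-1}{v^\beta-1}\qquad\text{for }v>0.\tag{5.2}$$

*Proof.* Let $\mathbf e$ be an independent exponential variable of mean one. The point $x<0$ with $\nu([x,0])=\mathbf e$ is independent of the unparameterized curve. By scale invariance, we may use $x$ in place of $-1$.

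Let $\sigma$ be the first time that $H$ exceeds $\mathbf e$. Since $H$ is $(\alpha-1)$-stable, it does so by a jump. Thus $T=\tau_\sigma$, and the preceding visit to $\mathbf R_-$ is at time $g=\tau_{\sigma-}$. Put $\Delta=T-g$. Integrating over $\mathbf e$ and using the compensation formula gives
$$\begin{aligned}\mathbf E\,e^{-ag-b\Delta}&=\mathbf E\sum_u e^{-a\tau_{u-}-H_{u-}}\,e^{-b(\tau_u-\tau_{u-})}\big(1-e^{-(H_u-H_{u-})}\big)\\&=\frac{\Psi(b,1)-\Psi(b,0)}{\Psi(a,1)}=\frac{a^\beta-1}{a-1}\cdot\frac{b^{1-\beta}-1}{b^\beta-1}.\end{aligned}$$
In particular $g$ and $\Delta$ are independent.

Partial fractions give $\mathbf E[(1+aA_\beta)^{-1}]=(a^\beta-1)/(a-1)$. So $g$ has the law of $\mathbf e'A_\beta$, where $\mathbf e'$ is another independent exponential variable. The variable $Z=\mathbf e'/\Delta$ satisfies $\mathbf P[Z>v]=\mathbf Ee^{-v\Delta}$, which is (5.2). Hence $g/\Delta$ has the law of $ZA_\beta$.

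The set $\mathcal R$ is independent of $(g,T)$. By the generalized arcsine law [Ber96, Chapter III], its last point before $T$ is $BT$, where $B$ is Beta$(r,1-r)$ and independent of $(g,T)$. The event in question is $\{BT<g\}$, which equals
$$\Big\{\frac g\Delta\cdot\frac{1-B}B>1\Big\}.$$
Since $(1-B)/B$ has the law of $A_r$, the result follows. ∎

### 5.2 Proof of Theorem 1.4

Take the triangle $(\mathbf H;-1,0,\infty)$, and let $\eta$ be the curve in (C5). The faces which touch both $\mathbf R_-$ and $\mathbf R_+$ correspond to the excursions of $\eta$ from $\mathbf R_+$ which reach $\mathbf R_-$. The curve visits the points of $\eta\cap\mathbf R_-$ in decreasing order. So a loop touches all three sides if and only if the excursion which first reaches $(-\infty,-1]$ visits $(-1,0)$ beforehand. That is,
$$p(\kappa)=\theta(\kappa,\kappa-6)=\mathbf P[ZA_\beta A_{r}>1],\qquad r=2\beta-1 .$$
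All three factors have full support in $(0,\infty)$, so $0<p(\kappa)<1$.

As $\kappa$ increases, $\beta$ and $r$ decrease. Then $A_\beta$ and $A_r$ increase strictly in the stochastic order, by their definition as ratios of Gamma variables. The right side of (5.2) also increases, since for $v\ne1$ the quantity $|v^{1-\beta}-1|$ increases and $|v^\beta-1|$ decreases. Hence $p$ is strictly increasing.

It remains to prove (1.1). Recall that
$$\int_0^\infty x^{z-1}\frac{1-x^c}{1-x}\,dx=\pi\big(\cot\pi z-\cot\pi(z+c)\big)$$
for $c\in(0,1)$ and $0<\operatorname{Re}z<1-c$. With (5.2) and the substitution $x=v^\beta$, this gives
$$s^{-1}\mathbf EZ^s=\alpha\pi\big(\cot\pi\alpha s-\cot\pi\alpha(s+1)\big)\qquad\text{for }0<\operatorname{Re}s<r.$$
By (5.1),
$$k(s):=\mathbf EA_\beta^s\,\mathbf EA_r^s=\sin(2\pi\beta)\big(\cot\pi(\beta-s)-\cot\pi(2\beta-s)\big).$$
This function has period $1$ and decays exponentially as $|\operatorname{Im}s|\to\infty$.

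Put $f(s)=\alpha\pi\cot(\pi\alpha s)\,k(s)$ and fix $s_0\in(0,r)$. Mellin inversion gives
$$p(\kappa)=\frac1{2\pi i}\int_{s_0+i\mathbf R}\big(f(s)-f(s+1)\big)\,ds=-\sum_{s_0<\operatorname{Re}s<s_0+1}\operatorname{Res}_sf.$$
Since $s_0+1<2\beta$, the only possible poles in this strip are $r$ and $\beta$.

At $r$, the function $k$ has residue $\sin(2\pi\beta)/\pi$, and $\cot\pi\alpha r=-\cot\pi\alpha$. So
$$\operatorname{Res}_rf=-\alpha\sin(2\pi\beta)\cot\pi\alpha .$$
At $s=\beta+v$ we have
$$\alpha\pi\cot\pi\alpha s=\frac1v+O(v),\qquad k(s)=\sin(2\pi\beta)\Big(-\frac1{\pi v}-\cot\pi\beta+O(v)\Big).$$
So $\operatorname{Res}_\beta f=-\sin(2\pi\beta)\cot\pi\beta$. Substituting the two residues proves (1.1). ∎

### 5.3 Ordinary SLE

**Lemma 5.2.** *The function $q(\kappa)=\theta(\kappa,0)$ is strictly increasing on $(4,8)$.*

*Proof.* Here $r=1-\beta$, which increases with $\kappa$. Since $A_r$ has the law of $1/A_\beta$, the variable $S=\log(A_\beta A_r)$ is symmetric. Its density is proportional to
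$$e^{rx}\int_0^\infty\frac{t^{2r-1}\,dt}{(1+t)(1+e^xt)}=\frac{\pi}{\sin2\pi r}\cdot\frac{\sinh((\beta-r)x/2)}{\sinh(x/2)}.$$
Averaging (5.2) over $v=e^{S}$ and $v=e^{-S}$ gives
$$2q(\kappa)-1=\mathbf E\left[\frac{\sinh((2r-\beta)S/2)}{\sinh(\beta S/2)}\right].\tag{5.3}$$
We will repeatedly use that $\sinh(ax)/\sinh(bx)$ decreases in $x>0$ when $0<a<b$.

Suppose that $\kappa\in[6,8)$. The function inside the expectation is non-increasing in $|S|$ and strictly increasing in $\kappa$. Since $\beta-r$ decreases with $\kappa$, the law of $|S|$ decreases in the likelihood ratio order. Thus $q$ is strictly increasing on $[6,8)$.

Suppose now that $\kappa\in(4,6]$. Put $m=\beta/r\ge2$, which decreases with $\kappa$, and $Y=r|S|/2$. Then (5.3) reads
$$1-2q(\kappa)=\mathbf E\left[\frac{\sinh((m-2)Y)}{\sinh(mY)}\right].$$
The function inside is non-increasing in $Y$ and strictly increasing in $m$. The density of $Y$ is proportional to $\sinh((m-1)y)/\sinh((m+1)y)$. The logarithmic derivative of this expression in $m$ is
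$$\frac{y}{\sinh((m-1)y)}\cdot\frac{\sinh 2y}{\sinh((m+1)y)},$$
which decreases in $y$. So $Y$ decreases stochastically with $m$, and $1-2q$ is strictly increasing in $m$. Thus $q$ is strictly increasing on $(4,6]$ as well. ∎

## 6 Proofs of the topological results

### 6.1 Proof of Theorem 1.1

By Lemma 4.1, Proposition 4.2 and the law of large numbers, the following holds almost surely for $i=1,2$. Every inner bead of $K_i$ is regular, and for either order of its terminals its signature has limiting frequency of ones equal to $p(\kappa_i)$. We may also assume that Lemma 4.3 holds for both backbones. These statements involve only the marginal laws, so they hold under any coupling.

Let $\Phi\colon U_1\to U_2$ be a homeomorphism between open subsets of $K_1$ and $K_2$. By Lemma 4.3, $U_1$ contains the residual sets of two inner beads with disjoint closures. By Lemma 3.2, their images are the residual sets of two beads of $K_2$. The residual set of a bead which is not inner contains $\partial\mathbf D$, so at least one of the two image beads is inner. Lemma 3.3 now gives:

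> $(*)$ There are inner beads $W_1$ of $K_1$ and $W_2$ of $K_2$, with $\partial W_i\subset U_i$, which have the same signature for suitable orders of their terminals.

For (i), statement $(*)$ forces $p(\kappa_1)=p(\kappa_2)$. Hence $\kappa_1=\kappa_2$ by Theorem 1.4.

For (ii), condition on $K_2$. It has countably many inner beads, and each signature is a countable set of sequences. Since $0<p(\kappa_1)<1$, an i.i.d. Bernoulli$(p(\kappa_1))$ sequence almost surely avoids any given countable set. By Lemma 4.1 and Proposition 4.2, almost surely no inner bead of $K_1$ has a signature which occurs in $K_2$. This rules out $(*)$.

For (iii), take $K_2=K_1$. For each access path $P$, the signatures of distinct exposed beads are conditionally independent given $\mathcal G_P$, and their conditional laws have no atoms. So by Lemma 4.1, almost surely any two inner beads with disjoint closures have different signatures, whatever the orders of their terminals.

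Suppose that $\Phi(z)\neq z$. Restrict $\Phi$ to a neighborhood of $z$ so that $U_1$ and $U_2$ lie in disjoint round disks. The beads in $(*)$ then have disjoint closures, which is a contradiction. ∎

### 6.2 Proof of Theorem 1.5

If $\kappa_2\notin(4,8)$, then $\eta_2$ is simple or space-filling and $\eta_1$ is neither [RS05, LSW04]. So assume that both parameters lie in $(4,8)$.

Let $\eta$ be a chordal $\mathrm{SLE}_\kappa$. Call an excursion of $\eta$ away from $\mathbf R$ a *crossing* if its endpoints are on opposite half-lines. By continuity, the ending times of crossings do not accumulate in $(0,\infty)$. They are unbounded because $\eta$ hits both half-lines at arbitrarily large times. Let $\sigma_0<\sigma_1<\cdots$ be those which exceed capacity time $1$. They are stopping times. Let $\xi_n$ be the indicator that the crossing which ends at $\sigma_{n+1}$ meets $\eta([0,\sigma_n])$.

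Condition on $\eta|_{[0,\sigma_n]}$. By symmetry we may assume that $\eta(\sigma_n)\in\mathbf R_+$. Map the unbounded complementary component to $\mathbf H$, sending the leftmost point of $\eta([0,\sigma_n])\cap\mathbf R$ to $-1$, the tip to $0$, and $\infty$ to itself. The remainder of $\eta$ becomes an $\mathrm{SLE}_\kappa$ curve $\widetilde\eta$, and the exposed boundary of $\eta([0,\sigma_n])$ becomes $[-1,0]$.

The next crossing ends when $\widetilde\eta$ first hits $(-\infty,-1]$, and it starts at the preceding visit to $\mathbf R_+$. So $\xi_n=1$ exactly when the last visit of $\widetilde\eta$ to $\mathbf R$ before hitting $(-\infty,-1]$ is on $\mathbf R_-$. This event has conditional probability $q(\kappa)$. Since $\xi_n$ is determined by $\eta|_{[0,\sigma_{n+1}]}$, the $\xi_n$ are i.i.d., and almost surely their limiting frequency of ones is $q(\kappa)$.

A homeomorphism of $\overline{\mathbf H}$ which takes $\eta_1$ to $\eta_2$ fixes $0$ and preserves or exchanges the two half-lines. It therefore takes crossings to crossings in order, and it preserves $(\xi_n)$ up to equivalence. This forces $q(\kappa_1)=q(\kappa_2)$, contrary to Lemma 5.2. ∎
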